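# Flat knots up to concordance: the cobordism group of open virtual strings is free

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify virtual strings (flat virtual knots) up to cobordism. Every cobordism class contains a unique flat knot of least crossing number. It is obtained from any diagram in the class by deleting crossings, every member of the class is ribbon concordant to it, and it can be computed. In particular, slice flat knots are ribbon, and sliceness and cobordism are decidable. We prove that Turaev's cobordism group of open strings is a free group of infinite rank, and we describe a basis. It follows that the concordance group of long virtual knots retracts onto a free group of infinite rank.

## 1. Introduction

A *closed virtual string* is the Gauss diagram of a generic oriented closed curve on an oriented surface: an oriented circle with one arrow for each double point. An *open string* is defined in the same way, with an interval in place of the circle. Strings are *homotopic* if they are related by flat Reidemeister moves. The homotopy classes are the flat virtual knots and the long flat virtual knots. We write $m(\alpha)$ for the least number of arrows, and $hg(\alpha)$ for the least genus of a supporting surface, in the homotopy class of $\alpha$.

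Two closed strings are *cobordant*, or *concordant*, if they are realized by curves on closed surfaces $F_0,F_1$ that are homotopic in a compact oriented 3-manifold with boundary $F_0\sqcup -F_1$. A string cobordant to the trivial string is *slice*. For an open string $\beta$, let $\beta^*$ be obtained by reversing the interval and all the arrows. Open strings $\alpha,\beta$ are cobordant if the closure of $\alpha\beta^*$ is slice. Their cobordism classes form a group $\mathcal O$ under concatenation. See [CKS, Tu].

### Previous results

Turaev [Tu] states that the main objective of the theory is the study, and eventually the classification, of homotopy classes and cobordism classes.

Homotopy is now well understood. Cahn [Cah] bounded $m(\alpha)$ using a refinement of Turaev's cobracket and conjectured an exact formula. Chernov, Freund and Sadykov [CFS] showed that a version of her operation computes $m(\alpha)$. By work of Hass–Scott [HS] and Ilyutko–Manturov–Nikonov [IMN], a closed string can be simplified to a minimal one without adding arrows, and minimal diagrams are unique up to third Reidemeister moves. Hence homotopy of closed strings is decidable; see [Cah] and [Che, §3].

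For cobordism, the known results are mainly obstructions.

* Carter [Car] found the first non-slice curves.
* Turaev [Tu] introduced the $u$-polynomial and based matrices. The $u$-polynomial maps $\mathcal O$ onto a free abelian group of infinite rank.
* Chen [Che] showed that based matrices do not detect sliceness. He determined sliceness for flat knots with at most seven crossings, with nine exceptions.
* Silver and Williams [SW] showed that open strings do not commute up to homotopy.
* For the concordance group $\mathcal{VC}$ of long virtual knots, Boden and Nagel [BN] proved that the classical concordance group embeds in it and asked for its structure. Chrisman [Chr] proved that $\mathcal{VC}$ is not abelian.

I know of no earlier classification up to cobordism, algorithm for cobordism, or determination of $\mathcal O$.

### New results

Say that $\alpha$ is *ribbon concordant to* $\beta$ if $\alpha$ can be turned into $\beta$ by flat Reidemeister moves, saddle moves that split a component in two, and deletions of circles without crossings. When $\beta$ is trivial, $\alpha$ is *ribbon* in the sense of [Che, Definition 5.2]. (Turaev uses the word for a stronger symmetry condition.)

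**Theorem A.** *Every cobordism class of closed or open strings contains exactly one homotopy class $\kappa$, its* core, *with the following property. If $\alpha$ lies in the cobordism class but not in $\kappa$, then*

1. *deleting a suitable nonempty set of arrows from $\alpha$ gives a string in $\kappa$;*
2. *$m(\alpha)>m(\kappa)$ and $hg(\alpha)>hg(\kappa)$;*
3. *$\alpha$ is ribbon concordant to $\kappa$.*

*In particular, every slice flat knot is ribbon.*

**Theorem B.** *The group $\mathcal O$ is free of countably infinite rank.*

Theorem 5.5 gives a basis and identifies the cores with the reduced words. In particular $\mathcal O$ is torsion-free, and two open strings commute up to cobordism only if they are cobordant to powers of one string.

**Theorem C.** *There are algorithms that compute the core of a closed or open string and decide whether two strings are cobordant.*

The last theorem concerns virtual knots. The *shadow* of a knot in $F\times I$ is its projection to $F$. Knots $K_i\subset F_i\times I$ are *virtually concordant* if they cobound a smooth annulus in $W\times I$, where $W$ is a compact connected oriented 3-manifold with $\partial W=F_0\sqcup -F_1$.

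**Theorem D.** *(1) Taking shadows gives a split surjection from $\mathcal{VC}$ onto the free group $\mathcal O$. Hence every countable group is a quotient of $\mathcal{VC}$, and every torsion element and every central element of $\mathcal{VC}$ has slice shadow.*

*(2) For $i=0,1$, let $K_i\subset F_i\times I$ be a knot whose shadow is a core realized on a surface of least genus. If $K_0$ and $K_1$ are virtually concordant, then there is an orientation-preserving identification $F_0\cong F_1=F$ under which they are concordant in $(F\times I)\times[0,1]$.*

The case $F=S^2$ of (2) is the theorem of Boden and Nagel.

The use of maximal compression bodies together with the characteristic submanifold follows Bonahon's work on cobordism of surface automorphisms [Bo]; see [AR] for recent related work on fibered knots. The length bound in §6 adapts ideas of Casson–Long [CL] and Maskit [Ma]. The device of passing to a cover and re-embedding it comes from [BN]. The pairing of crossings by a singular disc goes back to [Car]. The main new step is the cancellation result, Proposition 5.2.

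## 2. Pairs and cobordisms

A loop in a surface is *essential* if it is not null-homotopic. Boundary-parallel loops can be essential.

A *pair* $X=(F,a)$ consists of a compact connected oriented surface $F$ and a curve $a$, of one of two kinds.

* In a *closed pair*, $F$ is closed and $a$ is an oriented loop, up to free homotopy.
* In an *open pair*, $F$ has two boundary circles $\partial_-F$ and $\partial_+F$. The curve $a$ is a path from $\partial_-F$ to $\partial_+F$, up to homotopy keeping its ends on the boundary.

An isomorphism of pairs is an orientation-preserving homeomorphism matching the homotopy classes. We write $g(X)$ for the genus of $F$. A pair of genus zero is *trivial*; there is one of each kind.

A pair determines a homotopy class of strings. Conversely, if $a$ is generic with Gauss diagram $\alpha$, then a regular neighbourhood of $a\cup\partial F$ depends only on $\alpha$. Capping its boundary circles other than $\partial F$ with discs gives the *Carter pair* $X(\alpha)$. Call a generic curve $a$ *cellular* if the components of $F\setminus(a\cup\partial F)$ are discs. The curve of $X(\alpha)$ is cellular.

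A *cobordism* from $(F_0,a_0)$ to $(F_1,a_1)$ is a compact connected oriented 3-manifold $M$ in which $a_0$ is homotopic to $a_1$, with boundary as follows. In the closed case, $\partial M=F_0\sqcup -F_1$. In the open case,
$$\partial M=F_0\cup A_-\cup A_+\cup -F_1,$$
where $A_\pm$ is an annulus joining $\partial_\pm F_0$ to $\partial_\pm F_1$, and the ends of the path move in $A_\pm$. We may assume that they move along spanning arcs. The condition then says that the loop formed by $a_0$, $a_1^{-1}$ and these two arcs is null-homotopic in $M$. Additional closed boundary components would make no difference, since they can be filled with handlebodies.

Any pair realizing $\alpha$ is cobordant to $X(\alpha)$: attach 2-handles to $F\times I$ along the frontier of a regular neighbourhood of $a\cup\partial F$. Each Reidemeister move is realized by a homotopy on some surface. It follows that two pairs are cobordant exactly when their strings are.

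Open pairs are multiplied by gluing $\partial_+F_1$ to $\partial_-F_2$ so that the paths join. Genus is additive. For $X=(F,a)$ put $X^*=(-F,a^{-1})$. The manifold $F\times I$ shows that $XX^*$ is slice. These operations induce the product and inverse of $\mathcal O$.

Besides the loop theorem and prime decomposition, we use three standard facts.

**(E) Evenness.** Two transverse closed curves in the boundary of a simply connected 3-manifold meet in an even number of points. This holds because both curves bound in the 3-manifold.

**(G) Geodesics.** In a nonpositively curved surface with geodesic boundary, a geodesic loop is essential. So is a loop made of two geodesic segments that meet transversely.

**(JSJ) The characteristic submanifold** ([JS, Chapter V]; see also [Jo]). Let $M$ be a compact orientable irreducible 3-manifold, and let $T\subset\partial M$ be a nonempty compact surface with $\pi_1$-injective, non-simply-connected components. There is a compact submanifold $\Sigma\subset M$, with $\Sigma\cap\partial M\subset\operatorname{int}T$, that has the following properties.

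* Each component of $\Sigma$ is an $I$-bundle meeting $\partial M$ in its $\partial I$-bundle, or a Seifert fibered space meeting $\partial M$ in fibered annuli and tori.
* The frontier of $\Sigma$ consists of $\pi_1$-injective annuli and tori.
* Let $P$ be a compact connected orientable surface with boundary, other than a disc. Let $f:(P\times I,P\times\partial I)\to(M,T)$ be $\pi_1$-injective and not homotopic, as a map of pairs, into $T$. Then $f$ is homotopic, as a map of pairs, into $\Sigma$.

In our applications $f(P\times0)$ and $f(P\times1)$ lie in different components of $T$, so $f$ is not homotopic into $T$.

## 3. Compression

Write $X\succ Y$, where $X=(F,a)$ and $Y=(F',a')$, if there is a cobordism from $X$ to $Y$ of the form
$$C=(F'\times I)\cup(k\text{ one-handles}),\qquad k\ge1.$$
Here $F'=F'\times0$, and the handles are attached to the interior of $F'\times1$. Then $g(X)=g(Y)+k$. The group $\pi_1C$ is the free product of $\pi_1F'$ and a free group of rank $k$, and $\pi_1F\to\pi_1C$ is onto. The relation $\succ$ is transitive.

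Call $X$ **reduced** if there is no $Y$ with $X\succ Y$. If $X$ is not reduced, then $X\succ Y$ for some reduced $Y$.

Say that $X$ **fills** if every essential loop in $F$ meets every representative of $a$. It is enough to test simple loops, since the fundamental group of a subsurface is generated by simple loops. If $X$ fills and has positive genus, every generic representative of $a$ is cellular.

**Lemma 3.1.** *Let $X=(F,a)$ be reduced. Then $X$ fills, and $F$ is $\pi_1$-injective in every cobordism from or to $X$.*

*Proof.* We begin with an observation. Let $C$ be obtained from $F\times I$ by attaching 2-handles to one side along a nonempty family of disjoint essential curves, and let $S$ be the resulting compressed surface. Suppose that $a$ is homotopic in $C$ to a curve $a'$ in a component $F'$ of $S$. We claim that $X\succ(F',a')$.

In the open case $F'$ contains both boundary circles, because $a'$ joins them. So the other components of $S$ are always closed. Filling them with handlebodies turns $C$ into $F'\times I$ with 1-handles attached. It remains to see that the genus drops. Consider one of the attaching curves. If it is nonseparating, this is clear. If it separates, the side not giving rise to $F'$ contains no part of $\partial F$, and so it has positive genus. This proves the claim.

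If an essential simple closed curve misses $a$, the observation shows that $X$ is not reduced. Hence $X$ fills.

Now let $M$ be a cobordism from $X$ to another pair, and suppose that $F$ is not $\pi_1$-injective. Start with a collar of $F$. As long as its frontier compresses in the complement, add a neighbourhood of a compressing disc. The attaching curves can be taken disjoint, essential and pairwise non-parallel in $F$, so the process stops. We obtain $C\subset M$ as above, with at least one 2-handle. Its frontier $S$ is $\pi_1$-injective in $C$, and by the loop theorem also in $\overline{M\setminus C}$. Hence it is $\pi_1$-injective in $M$.

Let $h:Z\times I\to M$ be the homotopy between the two curves, where $Z$ is a circle or an interval. Make $h$ transverse to $S$. In the open case, arrange that each endpoint crosses $S$ once. If a circle of $h^{-1}(S)$ bounds a disc, redefine $h$ on that disc to map into $S$, and push it off $S$. In this way we remove all such circles.

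The set $h^{-1}(S)$ still separates $Z\times0$ from $Z\times1$. It therefore consists of essential circles in the closed case and of one arc in the open case. The component nearest to $Z\times0$ gives a curve in $S$ that is homotopic to $a$ in $C$. By the observation, $X$ is not reduced, a contradiction. ∎

**Lemma 3.2 (deleting arrows).** *Let $C$ realize $(F,a)\succ(F',a')$, with $a$ generic. Let $p:\hat C\to C$ be the cover corresponding to $\pi_1F'$. Lift the homotopy from $a'$ to $a$, starting in the distinguished copy of $F'$, to obtain a lift $\hat a$ of $a$.*

1. *The Gauss diagram of $\hat a$ is obtained from that of $a$ by deleting arrows, and it is homotopic to the string of $(F',a')$.*
2. *If $a$ is cellular, at least one arrow is deleted.*

*Proof.* (1) Double points of $\hat a$ project to double points of $a$, which gives the first assertion.

Let $D_1,\dots,D_{2k}\subset F'\times1$ be the feet of the handles. The cover $\hat C$ is a copy of $F'\times I$ with a piece $T_j$ attached along each $D_j$. Each $T_j$ is a tree of 1-handles and copies of $\tilde F'\times I$, where $\tilde F'$ is the universal cover. Thus $R_j=T_j\cap p^{-1}(F)$ is a planar surface.

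Choose a compact connected subsurface of $R_j$ containing $\partial D_j$ and $\hat a\cap R_j$. Embed it in $D_j$, by the identity on $\partial D_j$. These embeddings carry $\hat a$ to a curve $b$ in $F'$ with the same Gauss diagram.

There is a retraction $r:\hat C\to F'$ that is the projection on $F'\times I$ and sends $T_j$ into $D_j$. The curves $b$ and $r\hat a$ differ only inside the discs $D_j$. So $b\simeq r\hat a\simeq a'$ in $F'$.

(2) If no arrow is deleted, the whole graph $\Gamma=a\cup\partial F$ lifts to $\hat C$. But $\pi_1\Gamma\to\pi_1F\to\pi_1C$ is onto, and the cover is nontrivial. This is a contradiction. ∎

Let $D$ be a union of disjoint properly embedded discs in a 3-manifold $W$, and let $b$ be a curve in $\partial W$ transverse to $\partial D$. A *returning arc* is a subarc $w$ of $b$, between consecutive intersection points with $\partial D$, that leaves and returns to the same side of the same circle. It is a *wave* if it is homotopic into $D$ in $W$ relative to its ends.

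Given a returning arc $w$, choose an arc $e\subset\partial D$ with the same ends. *Surgery along $w$* replaces $w$ by $e$ in $b$, adds the new loop $we^{-1}$, and pushes both copies of $e$ off $\partial D$. It removes two intersection points. It is realized by a finger move along $e$ followed by a splitting saddle. If $w$ is a wave, the new loop is null-homotopic in $W$, and the homotopy class of $b$ in $W$ is unchanged.

**Lemma 3.3.** *If $b$ meets $D$ and is homotopic in $W$ to a curve missing $D$, then $b$ has a wave. Here $b$ is a loop, or a path whose ends stay off $D$ during the homotopy.*

*Proof.* The lifts of $D$ to the universal cover of $W$ have a dual tree, and $b$ lifts to an edge path in this tree. For a loop, the edge path is bi-infinite and periodic under a deck transformation that fixes a vertex, so it is bounded. For a path, it starts and ends at the same vertex. In either case it backtracks, and a backtrack is a wave. ∎

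**Lemma 3.4.** *If $X\succ Y$, the string of $X$ is ribbon concordant to the string of $Y$.*

*Proof.* Let $D$ be the union of the cocores of the handles of $C$. Perform surgeries along waves until all curves miss $D$. They then lie, after an isotopy, in $F'$ minus the feet of the handles. So we may regard them as curves on $F'$ without changing the Gauss diagram.

Since $C$ retracts onto $F'$, the new loops are null-homotopic in $F'$, and the remaining curve is homotopic to $a'$ in $F'$. Shrink the new loops to small circles and delete them. ∎

## 4. Reduced closed pairs are unique

**Proposition 4.1.** *Let $M$ be a cobordism from a closed pair $X=(F,a)$ to a reduced closed pair $Y=(F',a')$. Suppose that $F$ is $\pi_1$-injective in $M$.*

1. *If $g(Y)=0$, then $a$ is null-homotopic in $F$.*
2. *If $g(Y)>0$, then $X\cong Y$, and $M$ is the connected sum of $F'\times I$ with a closed manifold.*

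*In particular, cobordant reduced closed pairs are isomorphic.*

*Proof.* Part (1) is immediate.

For (2), Lemma 3.1 shows that $Y$ fills and that $F'$ is $\pi_1$-injective. So $a'$ has infinite order in $\pi_1M$. No loop fills a torus, so $g(Y)\ge2$.

Nontrivial elements of different free factors are not conjugate. Hence $F$ and $F'$ lie in the same prime summand $M_1$ of $M$, and the other summands are closed. The manifold $M_1$ is irreducible. The loops $a$ and $a'$ are homotopic in $M_1$, since $\pi_1M$ retracts onto $\pi_1M_1$.

Apply (JSJ) to this homotopy, with $T=F\sqcup F'$ and $P$ an annulus. We obtain a component $V$ of $\Sigma$ that meets both $F$ and $F'$, such that $a'$ is homotopic in $F'$ into a component $Q$ of $V\cap F'$. The curves of $\partial Q$ are essential and $Y$ fills, so $\partial Q=\emptyset$ and $Q=F'$.

Since $g(Y)\ge2$, the piece $V$ is an $I$-bundle. It is a product because its $\partial I$-bundle is disconnected. Its base is closed, so it has no frontier, and $M_1=V\cong F'\times I$. The product structure gives $X\cong Y$.

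For the last assertion, suppose that $X$ is reduced. Then $F$ is $\pi_1$-injective by Lemma 3.1. In case (1), $a$ is null-homotopic and fills, so $F$ is a sphere. ∎

## 5. The group of open strings

In this section all pairs are open, until the proof of Theorem A. A nontrivial pair is **prime** if it is not a product of two nontrivial pairs.

**Lemma 5.1.** *If $X$ is reduced, so are $X^*$ and every factor of $X$. A reduced slice pair is trivial.*

*Proof.* If $Y\succ Y'$, then $Y^*\succ Y'^*$ and $ZYZ'\succ ZY'Z'$ for all $Z,Z'$. This gives the first statement.

In a cobordism from $(F,a)$ to the trivial pair, the based loops $\partial_-F$ and $a\,(\partial_+F)\,a^{-1}$, suitably oriented, are homotopic. If $(F,a)$ is reduced, they are homotopic in $F$ by Lemma 3.1. So $F$ is an annulus. ∎

**Proposition 5.2 (cancellation).** *Suppose that $X_1$ and $X_2$ are reduced and that $X_1X_2$ is not. Then there is a nontrivial pair $U$ such that*
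$$X_1\cong X_1'U,\qquad X_2\cong U^*X_2'$$
*for some pairs $X_1'$ and $X_2'$.*

*Proof.* Both $X_1$ and $X_2$ have positive genus. Let $C$ realize $X_1X_2\succ X_3$, and write $X_i=(F_i,a_i)$. Insert an annulus $A$ between $F_1$ and $F_2$, so that
$$\partial C=F_1\cup A\cup F_2\cup A_+\cup(-F_3)\cup A_- .$$
The paths $a_1$, $a_2$, $a_3^{-1}$ and spanning arcs of the three annuli form a loop $\gamma$ that is null-homotopic in $C$.

The manifold $C$ is a handlebody, so it is irreducible. It is also a cobordism from $X_1$ to $X_3X_2^*$, and from $X_2$ to $X_1^*X_3$. By Lemma 3.1, $F_1$ and $F_2$ are $\pi_1$-injective in $C$.

Lift $\gamma$ to a loop $\tilde\gamma$ in the universal cover $\tilde C$. Let $\tilde a_i\subset\tilde\gamma$ be the lift of $a_i$. Let $\tilde F_i$ be the component of the preimage of $F_i$ containing $\tilde a_i$, and let $G_i\le\pi_1C$ be its stabilizer. Put
$$H=G_1\cap G_2.$$
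Let $y$ generate the stabilizer of the lift of $A$ crossed by $\tilde\gamma$. Then $y\in H$. As a boundary subgroup, $\langle y\rangle$ is maximal abelian in the free group $G_1$.

**Step 1: $H$ is not abelian.** Give $F_1$ and $F_2$ hyperbolic metrics with geodesic boundary. Take $a_1$ and $a_2$ to be small generic perturbations of the geodesics perpendicular to the boundary, and take $a_3$ generic. For $i=1,2$, distinct lifts of $a_i$ to $\tilde F_i$ then meet at most once. Also $\tilde a_1$ is disjoint from $y^n\tilde a_1$ for $n\neq0$.

Since $X_1$ and $X_2$ fill, the curves $a_1$ and $a_2$ are cellular. The curve of $X_1X_2$ is then cellular too, because the gluing merges one complementary disc from each side into a single disc. By Lemma 3.2(2), some crossing of this curve does not lift to $\tilde C/G_3$. Thus there is a deck transformation $\tau\notin G_3$ such that $\tau\tilde\gamma$ meets $\tilde\gamma$.

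Every point of $\tilde\gamma\cap\tau\tilde\gamma$ is a transverse point of $\tilde a_i\cap\tau\tilde a_i$ for some $i$, and such a point forces $\tau\in G_i$. There is no such point for $i=3$, and at most one for each of $i=1,2$. By (E), there is exactly one for each of $i=1,2$. Hence $\tau\in H$ and $\tau\notin\langle y\rangle$. So $J_0=\langle y,\tau\rangle\le H$ is not abelian.

**Step 2: $H$ is the group of a product region.** Let $\Sigma$ be given by (JSJ) for $(C,F_1\sqcup F_2)$. Let $J$ be a finitely generated group with $J_0\le J\le H$. It is free, so $J\cong\pi_1P$ for a compact orientable surface $P$ with boundary.

Realize the inclusions $J\le G_i$ by maps $P\to F_i$, for $i=1,2$. Their lifts $\tilde P\to\tilde F_i$ are $J$-equivariantly homotopic in the contractible space $\tilde C$. This gives a $\pi_1$-injective map
$$(P\times I,P\times\partial I)\to(C,F_1\sqcup F_2).$$
Homotope it into $\Sigma$ and lift the homotopy. We find a $J$-invariant component $\tilde V$ of the preimage of $\Sigma$ that meets both $\tilde F_1$ and $\tilde F_2$.

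Let $V$ be the image of $\tilde V$. A component of $V\cap F_1$ carries the nonabelian group $J$, so $V$ is an $I$-bundle. It meets both $F_1$ and $F_2$, so $V=Q\times I$. Its ends $Q_i\subset\operatorname{int}F_i$ have essential boundary curves and are therefore $\pi_1$-injective. Thus $\tilde V=\tilde Q\times I$, with ends $\tilde Q_i\subset\tilde F_i$.

The component $\tilde V$ does not depend on $J$. Indeed, two different choices would have disjoint $J_0$-invariant ends in $\tilde F_1$. Then $J_0$ would preserve the boundary line of the first end that separates it from the second. This is impossible, because that line has cyclic stabilizer.

Every element of $H$ lies in some such $J$, so $H$ preserves $\tilde V$. We deduce:

> $(*)$ The only lift of $V$ that meets both $\tilde F_1$ and $\tilde F_2$ is $\tilde V$.

For if $\sigma\tilde V$ meets both, then $\sigma\tilde F_i=\tilde F_i$ for $i=1,2$, and so $\sigma\in H$.

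**Step 3: the product region is a common factor.** For $i=1,2$, homotope $a_i$ relative to its ends so that it meets $\partial Q_i$ transversely in as few points as possible. Then $\tilde a_i$ meets each line over $\partial Q_i$ at most once. Otherwise its path in the dual tree would backtrack, and two intersection points could be removed.

Each lift of a frontier annulus of $V$ is a strip that separates $\tilde C$. It has one boundary line over $F_1$ and one over $F_2$. The loop $\tilde\gamma$ crosses it an even number of times. So if $\tilde\gamma$ meets the strip, then each of $\tilde a_1$ and $\tilde a_2$ crosses it exactly once. By $(*)$, the strip then lies in the frontier of $\tilde V$.

Hence $\tilde a_1$ meets no lift of $Q_1$ other than $\tilde Q_1$. It starts and ends outside $\tilde Q_1$, and it cannot return after leaving, since it would have to recross the same line. Since $X_1$ fills, $a_1$ meets every component of the nonempty set $\partial Q_1$. It therefore crosses $\partial Q_1$ exactly twice, once entering and once leaving.

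The element $y$ preserves $\tilde Q_1$ and the boundary line of $\tilde F_1$ at the end of $\tilde a_1$. It therefore preserves the boundary line of $\tilde Q_1$ between them. So a component $d$ of $\partial Q_1$ is parallel to $\partial_+F_1$. The annulus between $d$ and $\partial_+F_1$ does not contain $Q_1$, because $\pi_1Q_1$ is not abelian.

The path $a_1$ crosses $d$ an odd number of times, hence once, and it leaves $Q_1$ there. Thus $\partial Q_1$ has exactly one other component, through which $a_1$ enters. Let $u_1$ be the subpath of $a_1$ in $Q_1$, and put $U=(Q_1,u_1)$. We have shown that $X_1\cong X_1'U$. The pair $U$ is nontrivial because $\pi_1Q_1$ is not abelian. In the same way, $X_2\cong(Q_2,u_2)X_2'$.

Finally, suppose that $\tilde a_1$ enters $\tilde V$ through the strip $B$ and leaves through $B'$. Since these strips separate $\tilde C$, the path $\tilde a_2$ enters through $B'$ and leaves through $B$. So the identification $Q_1\to Q_2$ given by the product structure takes $u_1$ to $u_2^{-1}$, up to homotopy. It reverses the orientations induced from $\partial C$. Hence $(Q_2,u_2)\cong U^*$. ∎

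**Lemma 5.3.** *If $X$ is reduced and $X\cong YP\cong Y'P'$ with $P$ and $P'$ prime, then $P\cong P'$.*

*Proof.* If $Y$ or $Y'$ is trivial, then $X$ is prime and both are trivial. Otherwise the factorizations are given by non-peripheral simple closed curves $c$ and $c'$ in $F$. Each separates $\partial_-F$ from $\partial_+F$ and is crossed once by some representative of $a$.

The factors depend only on the isotopy class of the curve. Indeed, exactly one lift of $c$ separates the ends of a lift of $a$, and each of the two subpaths is determined up to homotopy by the two lines it joins. So we may take $a$, $c$ and $c'$ geodesic in a hyperbolic metric, and then perturb $a$ to miss any crossing points of $c$ with $c'$. Each of $c$ and $c'$ meets $a$ once.

Suppose that $c$ and $c'$ cross. Since they separate, they cross in at least two points. Join two such points by an arc of $c\setminus a$ and by an arc of $c'\setminus a$. By (G), this gives an essential loop missing $a$, contrary to Lemma 3.1.

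If $c$ and $c'$ are disjoint, they cobound a subsurface of positive genus, and one of $P$, $P'$ is not prime. Hence $c=c'$. ∎

**Lemma 5.4.** *A nontrivial reduced pair $X$ is not isomorphic to $X^*$.*

*Proof.* Suppose that $h$ is an orientation-reversing homeomorphism of $F$ with $h(a)\simeq a^{-1}$.

The geodesic representative of $a$, together with $\partial F$, cuts $F$ into discs. So only finitely many isotopy classes of simple closed curves have a given geometric intersection number with $a$. Hence every such class has a finite orbit under $h$. A power of $h$ therefore fixes every curve of a finite filling system. By the Alexander method, $h$ has finite order up to isotopy, where isotopies need not fix the boundary pointwise.

By Nielsen realization [Ke], every finite group of mapping classes is realized by isometries of a hyperbolic metric with geodesic boundary. So assume that $h$ is an isometry and that $a$ is the geodesic perpendicular to the boundary. Then $h(a(t))=a(1-t)$. The orientation-preserving isometry $h^2$ fixes $a$ pointwise, so $h^2$ is the identity.

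Put
$$M=F\times[0,1]\,/\,(x,1)\sim(h(x),1).$$
Near its fixed points $h$ is a reflection, so $M$ is a 3-manifold. It is orientable because $h$ reverses orientation. Since $h$ exchanges the boundary circles, $\partial M$ is the union of $F\times0$ and one annulus.

The image of $a\times1$ in $M$ is a path followed by its reverse. Thus $a\times0$ is homotopic into the annulus relative to its ends. So $X$ is slice, contrary to Lemma 5.1. ∎

By Lemma 5.4, the isomorphism classes of prime reduced pairs fall into two-element sets $\{P,P^*\}$. Let $\mathcal B$ contain one member of each.

**Theorem 5.5.** *The group $\mathcal O$ is free with basis $\mathcal B$. The reduced pairs are exactly the products $P_1\cdots P_n$, $n\ge0$, of prime reduced pairs with $P_{i+1}\not\cong P_i^*$ for all $i$. Cobordant reduced open pairs are isomorphic.*

*Proof.* We first show by induction on $n$ that every such product is reduced. Suppose that $P_1\cdots P_{n-1}$ is reduced and $P_1\cdots P_n$ is not. Proposition 5.2 gives a nontrivial $U$ with $P_1\cdots P_{n-1}\cong X'U$ and $P_n\cong U^*X''$. Since $P_n$ is prime, $U\cong P_n^*$. Lemma 5.3 then gives $P_{n-1}\cong P_n^*$, a contradiction.

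By Lemma 5.1, such a product is not slice when $n\geq1$. So the natural homomorphism from the free group on $\mathcal B$ to $\mathcal O$ is injective.

Conversely, a reduced pair is a product of primes, by induction on genus. By Lemma 5.1 these primes are reduced, and no two consecutive factors form a product $PP^*$. Every cobordism class contains a reduced pair, so the homomorphism is onto. Finally, two cobordant reduced pairs spell the same reduced word in the free group, so they are isomorphic. ∎

*Proof of Theorem B.* The group $\mathcal O$ is countable, and it is free by Theorem 5.5. Turaev's $u$-polynomial of the closure defines a homomorphism $\mathcal O\to\mathbb Z[t]$. Its image contains the linearly independent polynomials $pt-t^p$, $p\ge2$, which come from the strings $\alpha_{p,1}$ [Tu, §§3, 5]. So the rank is infinite. ∎

*Proof of Theorem A.* By Proposition 4.1 and Theorem 5.5, the cobordism class contains a unique reduced pair $Y$. Every other pair $X$ in the class satisfies $X\succ Y$. Let $\kappa$ be the homotopy class of the string of $Y$.

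Suppose that $\alpha$ lies in the cobordism class but not in $\kappa$. Then every pair $X$ realizing a string homotopic to $\alpha$ satisfies $X\succ Y$. Hence $hg(\alpha)>g(Y)=hg(\kappa)$.

Lemma 3.2, applied to the Carter pair $X(\alpha)$, gives (1). Applying (1) to a diagram with $m(\alpha)$ arrows gives $m(\alpha)>m(\kappa)$. Lemma 3.4 gives (3). Property (2) shows that $\kappa$ is unique. ∎

This proof also shows that the reduced pairs are exactly the least-genus realizations of cores.

## 6. The algorithm

**Lemma 6.1.** *Let $S$ be a union of boundary components of a compact orientable 3-manifold $W$, with a metric of constant curvature on each component. Suppose that some essential loop in $S$ is null-homotopic in $W$. Then a shortest such loop $c$ is a simple geodesic and bounds an embedded disc in $W$.*

*Proof.* The loop $c$ is a closed geodesic. It lifts to a closed geodesic $\tilde c$ in the boundary of the universal cover of $W$, and $\tilde c$ is a shortest essential loop in the preimage of $S$. By (G), $\tilde c$ has no proper subloop, so it is embedded.

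Suppose that a translate of $\tilde c$ crosses $\tilde c$ transversely. By (E) they cross at least twice. Join two crossing points by the shorter arc of each curve. The resulting loop is essential by (G), has length at most that of $c$, and has corners. It can be shortened, a contradiction.

So $c$ is a power of a simple geodesic $c_0$. The loop theorem, applied to an annular neighbourhood of $c_0$, shows that $c_0$ bounds a disc. By minimality, $c=c_0$. ∎

*Proof of Theorem C.* Let $X$ be a closed pair, and let $Y=(F',a')$ be the reduced pair cobordant to it. We construct a finite search tree that finds $Y$.

**The tree.** A *state* is a closed oriented surface $S$, possibly disconnected, with a main loop $a$ and a finite list of auxiliary loops. The root is $X$, with no auxiliary loops.

Let $c\subset S$ be an essential simple closed curve transverse to the loops. A *move along $c$* performs surgeries along returning arcs until all loops miss $c$, and then compresses $S$ along $c$. Each new loop $we^{-1}$ is added to the auxiliary list. Returning arcs and surgery depend only on $c$ and the loops, so no 3-manifold is needed. For a given $c$ there are finitely many moves, possibly none.

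To define the children of a state, give each component of $S$ a metric of constant curvature. Straighten the essential loops to geodesics and shrink the others to points. Let $\ell$ be the greatest length of a loop.

* **(i)** If some essential simple closed curve misses all the loops, choose one. The move along it gives the only child.
* **(ii)** Otherwise, the children are the results of all moves along simple closed geodesics $c$ of length at most $2\ell$ on components of positive genus. Any loop lying on $c$ is first pushed off it.

These steps are effective. For example, use the metrics given by regular $4g$-gons, whose deck groups have algebraic entries. Geodesics, their complementary regions, and the finite list of homotopy classes of bounded length can then be computed exactly. On a torus we use one geodesic in each class.

Each move decreases the sum of $2g-1$ over the components of positive genus $g$. So the tree is finite.

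If all the auxiliary loops of a state are null-homotopic in $S$, the state has an *output*. This is the pair $(S_0,a)$, where $S_0$ is the component containing the main loop.

**Every output is cobordant to $X$.** Let $V$ be the 3-dimensional trace of the compressions leading to the state. Undo the surgeries in reverse order. Inductively, all auxiliary loops are null-homotopic in $V$, and merging one back into another loop does not change the homotopy class of that loop in $V$. So the first and last main loops are homotopic in $V$. Filling the other boundary components gives a cobordism.

**Some output is $Y$.** Call a state *good* if there is a compact connected oriented $W$ with $\partial W=S\sqcup-F'$ in which the auxiliary loops are null-homotopic and $a\simeq a'$. The root is good. Choose a good state with no good child.

In case (i) the child is good, as one sees by attaching a 2-handle to $W$ along the chosen curve. So we are in case (ii).

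Suppose that some component of $S$ is not $\pi_1$-injective in $W$. Let $c=\partial D$ be given by Lemma 6.1. Since we are not in case (i), $c$ crosses one of the loops transversely. Every loop is homotopic off $D$ in $W$, so by Lemma 3.3 there is a wave $w$. Let $e$ be the shorter arc of $c$ joining its ends. The loop $we^{-1}$ is null-homotopic in $W$, and it is essential in $S$ by (G). Writing $|\cdot|$ for length,
$$|c|\le|w|+|e|\le\ell+\tfrac12|c|.$$
Hence $|c|\le2\ell$.

By Lemma 3.3 there is a move along $c$ that uses only waves. Cut $W$ along $D$, and take the connected sum of the pieces if there are two. The fundamental group is either unchanged or loses a free factor $\mathbb Z$. In both cases the auxiliary loops remain null-homotopic and the main loop remains homotopic to $a'$. So this child is good, a contradiction.

Thus $S$ is $\pi_1$-injective in $W$, and the auxiliary loops are null-homotopic in $S$. Since we are not in case (i), all components other than $S_0$ are spheres. Fill them with balls and apply Proposition 4.1. If $g(Y)>0$, it gives $(S_0,a)\cong Y$. If $g(Y)=0$, then $a$ is null-homotopic in $S_0$. Then $S_0$ is also a sphere, and again $(S_0,a)\cong Y$.

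**Conclusion.** An output of least genus is isomorphic to $Y$. This computes the core of a closed string. Two closed strings are cobordant exactly when their cores are homotopic, which is decidable by the results recalled in §1.

Open strings $\alpha$ and $\beta$ are cobordant exactly when the closure of $\alpha\beta^*$ is slice, which we can now decide. To find the core of an open string $\alpha$, choose a subdiagram with the fewest arrows among those cobordant to $\alpha$. By Theorem A(1), it represents the core. ∎

## 7. Virtual knots

*Proof of Theorem D.* (1) Suppose that long virtual knots $K$ and $K'$, with shadows $\alpha$ and $\alpha'$, are concordant. Then the closure of $K\#-K'$ bounds a disc in some $W\times I$ [BN, Lemma 3.3]. Projecting this disc to $W$ shows that the closure of $\alpha\alpha'^*$ is slice. So taking shadows defines a homomorphism $\mathcal{VC}\to\mathcal O$.

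It is onto because the crossings of any string can be resolved. It splits because $\mathcal O$ is free. The remaining claims hold because a free group of infinite rank maps onto every countable group, is torsion-free, and has trivial centre.

(2) The shadows are reduced pairs. They are cobordant, so they have the same genus. The genus zero case is [BN], so assume that the genus is positive. Let $\Lambda\subset W\times I$ be a concordance. By Proposition 4.1,
$$W=W_1\cup_{\partial B}W_2,\qquad W_1=(F\times[0,1])\setminus\operatorname{int}B,$$
where $B$ is an interior ball and $W_2$ is compact with boundary a sphere.

The cover $\hat W$ corresponding to $\pi_1F$ is a copy of $W_1$ with a piece $T$ attached along $\partial B$. Here $T$ is a tree of copies of the universal covers $\tilde W_1$ and $\tilde W_2$, glued along spheres.

The annulus $\Lambda$ lifts to an embedded annulus in $\hat W\times I$ with one end in the distinguished copy of $F_0\times I$. Its other end lies in the distinguished copy of $F_1\times I$. Indeed, all other lifts of $F_1$ are planes, and the shadow of $K_1$ is essential.

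The manifold $\tilde W_1$ embeds in $\mathbb R^3$. The manifold $\tilde W_2$ embeds in a 3-ball by [BN, §2.3], a consequence of geometrization. By Alexander's theorem, each boundary sphere of a piece embedded in $S^3$ bounds a ball complementary to that piece. We can therefore insert the pieces one at a time. This embeds any finite connected union of pieces of $T$ containing $\partial B$ into $B$, by the identity on $\partial B$.

The lifted annulus is compact, so it lies over $W_1$ and finitely many pieces. It is thus carried to an embedded annulus in $(F\times[0,1])\times I$ with the same ends. ∎
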